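\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathfrak F}
\newcommand{\G}{\mathfrak G}
\newcommand{\cQ}{\mathfrak Q}
\newcommand{\LL}{\mathfrak L}
\newcommand{\DD}{\mathfrak D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\tV}{\widetilde V}
\newcommand{\tF}{\widetilde{\F}}
\newcommand{\hF}{\widehat{\F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
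\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Path}{Path}
\DeclareMathOperator{\Germ}{Germ}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Deformations of free prefactorization algebras are Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18M70, 18N40, 81T17, 81T70}

\begin{document}

\begin{abstract}
We compute the operadic deformation complex of the prefactorization algebra of a free Batalin--Vilkovisky theory, without assuming that the theory is topological or holomorphic. As a dg Lie algebra, it is quasi-isomorphic to the algebra of effective interactions whose range shrinks to zero. Hence every formal deformation of the observables comes from a solution of the quantum master equation and the renormalization group equation, which is unique up to equivalence. This is a converse to the Costello--Gwilliam construction. It covers scalar, spinor and gauge fields in every dimension. For the scalar field, we identify the polynomial interactions with hyperfunction Lagrangians, and show that Lagrangians with finitely many derivatives do not suffice.
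\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent A perturbative quantum field theory is usually specified by an action functional. Costello and Gwilliam showed that a Batalin--Vilkovisky (BV) quantization of such an action produces a prefactorization algebra, which attaches a complex of observables to each region and a product to each inclusion of disjoint regions \cite{CG17,CG21}. The axioms of a prefactorization algebra mention neither fields nor an action. A priori, they could be satisfied by many objects that come from no action, and they could forget part of the action when there is one.

\medskip

\noindent Homotopy coherent prefactorization structures are the Maurer--Cartan elements of a convolution dg Lie algebra. Bruinsma, Schenkel and Vicedo \cite{BSV24} and Emprin and Takeda \cite{ET26} use classes in such Lie algebras to prove that various locally constant prefactorization algebras are not formal. The latter authors ask how much information a topological theory holds beyond its product and its linking operation. We take up this question for theories that need not be topological, in the following form: \textit{Near a free theory, does a prefactorization algebra contain anything besides an action functional?}

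\medskip

\noindent Answers are known in two special situations. A locally constant prefactorization algebra on $\R^m$ is an $E_m$-algebra, and its deformations can be computed from the work of Francis \cite{Fra13} and the formality theorem of Calaque and Willwacher \cite{CW15}; see \cite{CFG26} for Chern--Simons theory. For chiral theories in dimension two, the cohomology of free field vertex algebras was computed by Bakalov, De Sole and Kac \cite{BDK21}. For general theories, Hollands \cite{Hol09} and Hawkins \cite{Haw18} describe perturbations by Hochschild-type cohomology groups, in the settings of operator product expansions and of nets of algebras. We know of no computation of these groups, or of their analogue for prefactorization algebras, for a theory such as the scalar field on $\R^4$.

\medskip

\noindent We carry out this computation for prefactorization algebras. Let $\F$ be the quantum observables of a free theory on a manifold $M$, and let $\Def(\F)$ be its operadic deformation complex, formed with continuous cochains. On the other side, let $\LL$ be the dg Lie algebra of families of smooth interactions, indexed by a scale $s\geqslant0$, whose range tends to zero as $s\to\infty$. A Maurer--Cartan element of $\LL$ is an effective action $S(s)$ satisfying
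\[
(Q+\Delta)S+\tfrac12\{S,S\}=0\ ,\qquad \partial_sS=(Q+\Delta)J+\{S,J\}
\]
for a given family $J(s)$, whose range also tends to zero. These are the quantum master equation and the renormalization group equation. We call such an element an \emph{effective theory}.

\medskip

\begin{introtheorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
For every free BV theory with a local propagator, the dg Lie algebras $\LL$ and $\Def(\F)$ are quasi-isomorphic. In particular:
\begin{enumerate}
\item every formal deformation of $\F$ as a homotopy prefactorization algebra is the algebra of observables of an effective theory;
\item two effective theories give equivalent deformations if and only if they are gauge equivalent;
\item every infinitesimal automorphism of such a deformation is generated by an element of $\LL$.
\end{enumerate}
\end{introtheorem}

\noindent The hypothesis holds for the massive scalar field on any complete Riemannian manifold. On $\R^m$ it holds for spinors, Maxwell theory, abelian BF and Chern--Simons theories, and their holomorphic analogues. Part (3) is a converse to Noether's theorem.

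\medskip

\noindent The proof has three steps. We first resolve $\F$ by a free algebra whose generators are \emph{connected clusters} of linear observables. This is an explicit counterpart of the stratification by diagonals used in chiral Koszul duality \cite{BD04,FG12}. We then show that a derivation of this resolution amounts to a differential operator of arbitrarily short range on the space of fields. Finally, the BV pairing turns these operators into differential forms, and a Poincar\'e lemma leaves only the functions, as in the Hochschild cohomology of a Weyl algebra. Formality of the little disks is not used.

\bigskip

\paragraph{\bf Local Lagrangians}
The word ``Lagrangian'' in the title is meant in Wilson's sense: the action exists at each scale and becomes local only in the limit. We describe this limit for interactions of bounded polynomial degree. The description shows that the main theorem would be false for the finite-order local functionals of \cite{Cos11,CG21}.

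\begin{introtheorem}[Propositions~\ref{prop:local} and~\ref{prop:scalar}]
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The classes of $\Def(\F)$ of bounded polynomial degree form the direct sum, over $N\geqslant1$, of the symmetric local cohomology of the free complex on $M^N$ along the diagonal.
\item For the massive scalar field on $\R^m$ or on a flat torus, the first-order deformations of bounded degree are the hyperfunction Lagrangians modulo the equations of motion. Each of them extends to all orders.
\item On a flat torus of dimension $m\geqslant2$, some of these deformations come from no Lagrangian with finitely many derivatives.
\end{enumerate}
\end{introtheorem}

\noindent All our results concern formal deformations; we make no claim about convergence in the coupling constants.

\section{Deformation complexes}

\noindent This section fixes the setting and introduces the free theories. Throughout, $M$ is a connected manifold of dimension $m$ with a complete Riemannian metric. Differentials have degree one, commutators are graded, and the Koszul sign rule is in force.

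\subsection{Continuous prefactorization algebras}

\begin{definition}[Prefactorization operads]
The colors of the operad $\cP$ are the nonempty connected open subsets of $M$. For $n\geqslant0$, it has one operation $(U_1,\ldots,U_n)\to U$ if the $U_i$ are pairwise disjoint subsets of $U$, and none otherwise. We write $j\colon\cP_M\to\cP$ for the inclusion of the full suboperad on the open sets diffeomorphic to $\R^m$, called \emph{disks}. This is the operad used in \cite{BSV24,ET26}.
\end{definition}

\noindent We want all linear maps to be continuous. Call a nuclear Fr\'echet space a \emph{test space}. Let $\cV$ be the category of linear presheaves on test spaces, with the colimit-preserving tensor product that extends the completed one. Colimits and quasi-isomorphisms are checked on each test space, and test spaces are projective.

\medskip

\noindent For a vector bundle $V$, the space $V(U)$ of compactly supported smooth sections over $U$ defines the presheaf of continuous maps $T\to V(U)$. Any such map lands in the sections supported in one compact set, so $V(U)$ is a filtered union of test spaces. It follows that $V(U)^{\otimes l}=\Gamma_c(U^l,V^{\boxtimes l})$, and that multilinear maps between such spaces are the separately continuous ones. By a partition of unity, $V(U)$ is a retract of a sum of test spaces, hence projective.

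\medskip

\noindent A \emph{prefactorization algebra} will mean an algebra over $\cP$ or $\cP_M$ in complexes in $\cV$. Equivalently, it is an algebra in complexes of vector spaces over an operad colored by pairs $(U,T)$. These algebras therefore form a model category, whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections \cite{Hin97,Hin15}. A \emph{cell algebra} is one which is free as a graded algebra on a well-ordered family of projective objects, the differential of each lying in the subalgebra generated by the earlier ones. Cell algebras are cofibrant.

\subsection{Derivations}
For a morphism $\cQ\to\G$, let $\Der(\cQ,\G)$ be the complex of derivations along it. We use the following standard facts \cite[Sections~7--8]{Hin97}. If $\cQ$ is cofibrant, this complex takes quasi-isomorphisms in $\G$ to quasi-isomorphisms, and surjections to surjections. It also takes quasi-isomorphisms between cofibrant algebras $\cQ$ to quasi-isomorphisms. The dg Lie algebra $\Der(\cQ)=\Der(\cQ,\cQ)$ of a cofibrant algebra depends, up to quasi-isomorphism, only on the quasi-isomorphism type of $\cQ$.

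\begin{definition}[Deformation complex]
We set $\Def(\F)=\Der(\cQ)$, where $\cQ\to\F$ is a cofibrant resolution. Let $R$ be an Artinian local $\R$-algebra with residue field $\R$ and maximal ideal $\mathfrak m$. A \emph{deformation} of $\F$ over $R$ is an algebra $(\cQ\otimes R,d+\theta)$, where $\theta$ is a Maurer--Cartan element of $\Der(\cQ)\otimes\mathfrak m$. Deformations are \emph{equivalent} if they are gauge equivalent. We also allow $R=\R[[t]]$, with $t$-adically completed tensor products.
\end{definition}

\begin{remark}
If the complexes $\F(U)$ are cofibrant, as they will be, one can take for $\cQ$ the bar--cobar resolution. Then $\Def(\F)$ is modeled by the convolution dg Lie algebra of \cite[Section~2]{ET26}, twisted by the structure of $\F$, with continuous cochains and with the weight-zero component included. So the differentials and all structure maps may vary, and may acquire higher homotopies.
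\end{remark}

\begin{lemma}\label{lem:action}
Let a dg Lie algebra $\LL$ act by derivations on $\G$. Suppose that the induced map $\LL\to\Der(\cQ,\G)$ is a quasi-isomorphism for one cofibrant resolution $q\colon\cQ\to\G$. Then this holds for all of them, and $\LL\simeq\Def(\G)$ as dg Lie algebras. The deformation corresponding to a Maurer--Cartan element $I\in\LL\otimes\mathfrak m$ is quasi-isomorphic to $(\G\otimes R,d+I)$.
\end{lemma}

\begin{proof}
Any two cofibrant resolutions map over $\G$ to a third one which is surjective. This proves the first claim and lets us assume that $q$ is surjective. Consider the dg Lie algebra
\[
\LL'=\{(\theta,I)\in\Der(\cQ)\times\LL\ :\ q\theta=Iq\}\ .
\]
It is the pullback of the surjective quasi-isomorphism $\Der(\cQ)\to\Der(\cQ,\G)$ along a quasi-isomorphism, so both projections are quasi-isomorphisms. A Maurer--Cartan element $(\theta,I)$ makes $q\otimes R$ a morphism of twisted algebras. It is a quasi-isomorphism by the $\mathfrak m$-adic filtration.
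\end{proof}

\subsection{Free theories}

\begin{definition}[Free theory]
A \emph{free theory} consists of a graded vector bundle $V$ of finite total rank, a differential operator $Q$ of degree one with $Q^2=0$, and a $Q$-invariant graded symmetric pairing $\langle-,-\rangle$ of degree one on $V(M)$. The pairing is required to be the integral of a fiberwise nondegenerate density-valued form. The \emph{observables} are
\[
\F(U)=\Bigl(\bigoplus_{l\geqslant0}\Sym^lV(U),\ Q+\Delta\Bigr)\ ,
\]
where the second-order operator $\Delta$ contracts two factors using the pairing. The structure maps extend by zero and multiply.
\end{definition}

\noindent This is the construction of \cite[Chapter~4]{CG17} at $\hbar=1$. The BV bracket is defined by
\[
\Delta(fg)=(\Delta f)g+(-1)^{|f|}f\,\Delta g+(-1)^{|f|}\{f,g\}\ .
\]
It makes $\F(M)[-1]$ a dg Lie algebra with differential $Q+\Delta$.

\begin{definition}[Local propagator]
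A \emph{local propagator} is a continuous operator $P$ of degree $-1$ on $V(M)$, whose kernel is properly supported and smooth off the diagonal, such that $G(v,w)=-\langle Pv,w\rangle$ is graded symmetric and
\[
[Q,P]=1-K\ ,
\]
where $K$ has a smooth kernel that vanishes near the pairs of points at distance at most $1$.
\end{definition}

\noindent The metric is only auxiliary and may be rescaled. Any Green's operator, symmetrized and cut off at large distances, is a local propagator. An example is the massive scalar field, where $V(U)=C^\infty_c(U)[1]\oplus C_c^\infty(U)$ and $Q=\mu^2-\nabla^2$ with $\mu>0$.

\medskip

\noindent More generally, let $Q$ have constant coefficients on $\R^m$ or on a flat torus. Put $D=QQ^*+Q^*Q$ and suppose that the scalar operator $\det D$ is elliptic, with fundamental solution $E$ on $\R^m$. The adjugate of $D$ commutes with $Q$, so convolution with $Q^*\operatorname{adj}(D)E$ is a Green's operator. This covers the other examples in the introduction.

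\medskip

\noindent From now on we fix a free theory with a local propagator. For $\delta>0$, multiply the kernel of $P$ by a symmetric cutoff equal to one near the diagonal. We obtain operators $P_\delta$ and $K_\delta$ that enlarge supports by at most $\delta$, such that
\begin{equation}\label{eq:parametrix}
[Q,P_\delta]=1-K_\delta\ ,\qquad K_\delta\text{ has a smooth kernel.}
\end{equation}
By symmetry, the transpose of $P_\delta$ also preserves smooth sections.

\section{Effective interactions}

\noindent We now define the dg Lie algebra $\LL$ and its action on observables, and state the main theorem. We then compare interactions of a fixed range with differential operators of the same range.

\subsection{Interactions and scales}
A kernel on $M^N$ has \emph{range} at most $\eps$ if it is supported in the set $Z_\eps$ of tuples of diameter at most $\eps$. A family of such kernels is \emph{locally finite} if, for each compact subset of $M$, only finitely many of their supports contain a tuple with a point in it.

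\begin{definition}[Interactions]
Let $\cO_\eps$ be the space of locally finite sums $\sum_{N\geqslant1}I_N$, where $I_N$ is a smooth graded symmetric section of $V^{\boxtimes N}$ of range at most $\eps$. We call $N$ the \emph{polynomial degree}, and put $\cO=\bigcup_\eps\cO_\eps$.
\end{definition}

\noindent Every interaction is a locally finite sum of elements of $\F(M)$ of the same range. So $Q+\Delta$ and the bracket extend termwise to $\cO$, once constant terms are discarded. The differential preserves $\cO_\eps$, and $\{\cO_\eps,\cO_{\eps'}\}\subset\cO_{\eps+\eps'}$. The dg Lie algebra $\cO[-1]$ acts on $\F(M)$ by the operators $\{I,-\}$. These are derivations of the commutative product, and they enlarge supports by at most the range of $I$.

\medskip

\noindent Let $\Omega[n,n+1]$ denote the polynomial forms in a variable $s\in[n,n+1]$. For a tower of complexes $C_0\leftarrow C_1\leftarrow\cdots$, let $\Path(C_\bullet)$ be the complex of sequences $a_n\in\Omega[n,n+1]\otimes C_n$ such that $a_{n+1}(n+1)$ maps to $a_n(n+1)$. Integration gives a natural quasi-isomorphism to the usual homotopy limit, the fiber of $1-\mathrm{shift}$ on $\prod_nC_n$. By Milnor's exact sequence, a map of towers that is a pro-isomorphism on each cohomology group induces a quasi-isomorphism on $\Path$. For a constant tower we write $\Path(C)$.

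\begin{definition}[Effective theories]
Let $\LL\subset\Path(\cO)[-1]$ be the dg Lie subalgebra of paths whose range on $[n,n+1]$ tends to zero as $n\to\infty$. An \emph{effective theory} over $R$ is a Maurer--Cartan element of $\LL\otimes\mathfrak m$.
\end{definition}

\noindent Writing such an element as $S+ds\,J$ gives the two equations of the introduction. Put $\eps_n=2^{-n-2}$. The complex $\LL[1]$ is the directed union of the complexes $\Path(\cO_{\eps'_\bullet})$, over the nonincreasing sequences $\eps'_n\geqslant\eps_n$ that tend to zero. The inclusions between these towers are pro-isomorphisms. Hence we have a quasi-isomorphism
\begin{equation}\label{eq:fixed}
\Path(\cO_{\eps_\bullet})[-1]\xrightarrow{\ \sim\ }\LL\ .
\end{equation}

\begin{remark}
This definition is a variant of Costello's \cite{Cos11,CG21}. There the interactions are distributions and the operator $\Delta$ is smoothed, whereas here the interactions are smooth and $\Delta$ is not. Costello also uses one particular flow, while we allow any flow generated by a short-range $J$, as in Wegner's form of the renormalization group \cite{Weg74}. The loop expansion corresponds to giving a term with $g$ loops and $N$ legs the weight $t^{2g-2+N}$.
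\end{remark}

\subsection{Observables of an effective theory}
An interaction of positive range does not preserve supports, so $\LL$ does not act on $\F$ itself. As in the construction of the factorization product in \cite{CG21}, one must pass to short distances.

\medskip

\noindent For a complex $C$, let $\Germ(C)$ be the quotient of $\Path(C)$ by the paths that vanish for large $s$. These paths form an acyclic complex, so the inclusion of constants $C\to\Germ(C)$ is a quasi-isomorphism. For a compact set $A\subset M$, let $\F_A\subset\F(M)$ consist of the observables with all variables supported in $A$. Define, for each test space $T$,
\[
\hF(U)(T)=\colim_{A\subset U}\Germ\bigl(\F_A(T)\bigr)\ ,\qquad
\F^+(U)(T)=\Germ\bigl(\F(U)(T)\bigr)\ .
\]
Multiplication of paths makes these $\cP$-algebras, and the maps $\F\to\hF\to\F^+$ are quasi-isomorphisms. If $I\in\LL$ and $f$ is a germ supported in $A\subset U$, then $\{I,f\}$ is eventually supported in any given compact neighborhood of $A$. Thus $\LL$ acts on $\hF$ by derivations. The \emph{observables} of an effective theory $I$ are
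\[
\F_I=\bigl(\hF\otimes R,\ d_s+Q+\Delta+\{I,-\}\bigr)\ .
\]

\begin{theorem}\label{thm:main}
For a free theory with a local propagator, the action of $\LL$ on $\hF$ induces quasi-isomorphisms of dg Lie algebras
\[
\LL\simeq\Def(\F)\qquad\text{and}\qquad\LL\simeq\Def(j^*\F)\ .
\]
\end{theorem}

\noindent The proof is completed in Section~\ref{sec:proof}.

\subsection{A Poincar\'e lemma}
For $k\geqslant1$, let $\cK^k_\eps$ be the space of locally finite sums, over $l\geqslant0$, of maps
\[
\Sym^kV(M)\longrightarrow\Sym^lV(M)
\]
given by smooth kernels on $M^{k+l}$ of range at most $\eps$. An element of $\cK^k_\eps$ acts on $\F(M)$ as a differential operator of order $k$: one applies it to $k$ factors of a monomial in all possible ways and multiplies by the other factors. The product $\cK_\eps=\prod_{k\geqslant1}\cK^k_\eps$ acts too, since only finitely many $k$ contribute on a given observable. The proof below shows that it is stable under the differential $[Q+\Delta,-]$.

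\begin{proposition}\label{prop:poincare}
For $\eps\leqslant1$, the map $\cO_\eps[-1]\to\cK_\eps$ sending $I$ to $\{I,-\}$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
For $w\in V(M)$, let $\partial_w$ be the derivation extending $\langle w,-\rangle$. Since the pairing is fiberwise nondegenerate, an element of $\cK^k_\eps$ is a locally finite sum of elements of
\[
\Sym V(M)\otimes\Sym^k\bigl(V(M)[-1]\bigr)\ ,
\]
where $f\otimes w_1\cdots w_k$ acts as $f\,\partial_{w_1}\cdots\partial_{w_k}$. We regard these as polynomial $k$-forms on the space of fields. The operator $\Delta$ commutes with each $\partial_w$, so
\[
[\Delta,f\,\partial_{w_1}\cdots\partial_{w_k}]
=(\Delta f)\,\partial_{w_1}\cdots\partial_{w_k}+(-1)^{|f|}\{f,-\}\,\partial_{w_1}\cdots\partial_{w_k}\ .
\]
The differential of $\cK_\eps$ is therefore $Q+\Delta+\mathsf d$. Here $Q$ acts on all variables, $\Delta$ acts on $f$ only, and $\mathsf d$ is the de Rham differential, which moves one variable from the first tensor factor to the second. Setting $\cK^0_\eps=\cO_\eps$, the same formula defines a differential on $\prod_{k\geqslant0}\cK^k_\eps$. Up to a shift and signs, this is the cone of the map in the statement.

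\medskip

\noindent Let $\partial_G$ contract two variables of $f$ using $G$. It commutes with $\mathsf d$ and $\Delta$. Since $K$ vanishes at distances at most $1$, we have $[Q,\partial_G]=\Delta$ on kernels of range at most $1$. Hence
\begin{equation}\label{eq:wick}
e^{-\partial_G}\,(Q+\mathsf d)\,e^{\partial_G}=Q+\Delta+\mathsf d\ ,
\end{equation}
the exponentials being locally finite sums. Let $\mathsf e$ be contraction with the Euler vector field, which moves one variable back to the first factor. It anticommutes with $Q$, and $[\mathsf d,\mathsf e]$ is multiplication by the total number $k+l$ of variables. This number is never zero, as constants were discarded. So $\mathsf e/(k+l)$ is a contracting homotopy for $Q+\mathsf d$. All these operators preserve the range and local finiteness. They change $k$ by at most one, so they are defined on the product.
\end{proof}

\section{The cluster resolution}\label{sec:proof}

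\noindent In this section we construct a cofibrant resolution of $\F$ that is filtered by scale. We identify its derivations with short-range differential operators, and deduce Theorem~\ref{thm:main}.

\subsection{A free resolution}
For each $n\geqslant0$, choose a locally finite family of open metric balls $B_i$ of radius $2^{-n}$, called the balls of \emph{level} $n$. The \emph{core} $C_i$ is the concentric closed ball of half the radius. We require that the interiors of the cores of each level cover $M$.

\medskip

\noindent Let $\sigma=(i_0,\ldots,i_p)$ be a tuple of balls, of arbitrary levels, whose cores have a common point. Let $V_\sigma$ be the complex of sections of $V$ supported in $\bigcap_aC_{i_a}$, shifted by $p$. Its \emph{carrier} is the connected open set $B_\sigma=\bigcup_aB_{i_a}$. Form the \v Cech complex
\[
\tV(U)=\Bigl(\bigoplus_{B_\sigma\subset U}V_\sigma,\ \partial+Q\Bigr)\ ,
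\]
where $\partial$ is the alternating sum of the deletions of one index. Summing the components with $p=0$ gives a cochain map $\pi\colon\tV(U)\to V(U)$. Let $\tV_n\subset\tV$ be the subcomplex that uses only levels at most $n$.

\begin{lemma}\label{lem:cech}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $\pi\colon\tV(U)\to V(U)$ is a homotopy equivalence.
\item For each $n$, there are a cochain map $\iota\colon V(M)\to\tV_n(M)$ with $\pi\iota=1$ and a homotopy $\eta$ between $1$ and $\iota\pi$ on $\tV_n(M)$. Applied to a section $v$, both only adjoin balls of level $n$ whose cores meet $\supp v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjoin $V(U)$ as the term of the empty tuple, which gives the cone of $\pi$. The interiors of the cores of the balls contained in $U$ cover $U$. Choose a locally finite partition of unity $(\rho_i)$ on $U$ subordinate to them. The operator $h(v_\sigma)=\sum_i(\rho_iv)_{i\sigma}$ satisfies $[\partial,h]=1$, so
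\[
[\partial+Q,h]=1+[Q,h]\ .
\]
The operator $[Q,h]$ commutes with the differential. It raises the degree in $V$, so it is nilpotent. Therefore $h(1+[Q,h])^{-1}$ contracts the cone, proving (i). For (ii), apply the same construction to $\tV_n(M)$, with a partition of unity that uses only level $n$. Then $\iota$ and $\eta$ are the restrictions of the contraction to $V(M)$ and to $\tV_n(M)$.
\end{proof}

\noindent Pull the pairing back along $\pi$, and define
\[
\tF(U)=\bigl(\Sym\tV(U),\ \partial+Q+\Delta\bigr)\ .
\]
Define $\tF_n\subset\tF$ in the same way from $\tV_n$. These are $\cP$-algebras, because sections with disjoint carriers pair to zero. The graded object $\tF(U)$ is a direct sum of summands indexed by multisets $c=\{\sigma_1,\ldots,\sigma_k\}$. We call $k$ the \emph{length} and $|c|=\bigcup_aB_{\sigma_a}$ the \emph{carrier} of $c$. We say that $c$ is a \emph{cluster} if $k\geqslant1$ and $|c|$ is connected.

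\begin{proposition}\label{prop:cell}
The map $\pi\colon\tF\to\F$ is a quasi-isomorphism. The algebra $\tF$ is a cell algebra, generated by the summands indexed by clusters $c$, each placed at the color $|c|$. The algebra $\tF_n$ is generated by a subfamily of these.
\end{proposition}

\begin{proof}
Filter by length. The first claim then follows from Lemma~\ref{lem:cech}(i), by taking symmetric powers.

Every multiset splits uniquely into clusters with pairwise disjoint carriers, according to the components of its carrier. This is exactly the description of the free $\cP$-algebra on the stated generators. In each degree, a generator is a retract of a test space. Order the generators by length, then by total \v Cech degree, then by decreasing degree in $V$. The operator $Q$ raises the degree in $V$, and $\Delta$ lowers the length. The operator $\partial$ lowers the \v Cech degree, and may split a cluster into shorter ones. So the differential of a generator involves only earlier generators.
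\end{proof}

\subsection{Derivations at a finite scale}
Put $\DD_n=\Der(\tF_n,\F)$. By Proposition~\ref{prop:cell}, the restriction maps $\DD_{n+1}\to\DD_n$ are surjective, and their limit is $\Der(\tF,\F)$. Hence we have a quasi-isomorphism
\begin{equation}\label{eq:limit}
\Der(\tF,\F)\xrightarrow{\ \sim\ }\Path(\DD_\bullet)\ .
\end{equation}

\noindent The factors of a monomial in $\tF_n(U)$ are supported at distance at least $2^{-n-1}>\eps_n$ from the complement of $U$. So if $\theta\in\cK_{\eps_n}$, then $\theta\pi$ maps $\tF_n(U)$ into $\F(U)$. For the same reason, the kernel of $\theta$ cannot take inputs from two disjoint open sets at once. Thus $\theta\pi$ is a derivation of $\cP$-algebras, and we obtain a map of towers of complexes
\[
\alpha_n\colon\cK_{\eps_n}\longrightarrow\DD_n\ ,\qquad\theta\longmapsto\theta\pi\ .
\]

\begin{proposition}\label{prop:kernel}
The map $\alpha$ induces a quasi-isomorphism $\Path(\cK_{\eps_\bullet})\to\Path(\DD_\bullet)$.
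\end{proposition}

\begin{proof}
Filter both towers by the condition of vanishing on all monomials of length less than $k$. These filtrations are complete, and $\alpha$ preserves them. The homotopy limit, computed as the fiber of $1-\mathrm{shift}$, inherits a complete filtration. It therefore suffices to fix $k\geqslant1$ and to show that
\[
\alpha_n\colon\cK^k_{\eps_n}\longrightarrow\gr^k\DD_n
\]
is a pro-isomorphism on cohomology.

By freeness, $\gr^k\DD_n$ consists of the maps $\theta\colon\Sym^k\tV_n(M)\to\F(M)$ that send the summand of each cluster $c$ into $\F(|c|)$ and vanish on the other summands. On both sides, the differential is that of a complex of maps into $\F(M)$, with no term $\Delta$ on the source.

Given $n$, choose $n'$ so large that $\delta=2^{-n'}$ satisfies $(3k+2)\delta\leqslant\eps_n$. Take $\iota$ and $\eta$ from Lemma~\ref{lem:cech}(ii) at level $n'$. We will show that
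\[
\beta\colon\gr^k\DD_{n'}\longrightarrow\cK^k_{\eps_n}\ ,\qquad\beta\theta=\theta\circ\Sym^k(\iota K_\delta)\ ,
\]
is well defined, and that $\beta\alpha_{n'}$ and $\alpha_n\beta$ are homotopic to the transition maps of the two towers.

\medskip

\noindent\textit{The map $\beta$.} Let $K_x=K_\delta(-,x)$. This is a section of $V$ supported within $\delta$ of $x$, and it depends smoothly on $x$. The kernel of $\beta\theta$ is
\[
(x_1,\ldots,x_k)\longmapsto\theta(\iota K_{x_1}\cdots\iota K_{x_k})\ .
\]
Locally in the $x_a$, only finitely many clusters contribute, and $\theta$ maps each of their summands into a Fr\'echet space of observables of bounded polynomial degree. So the kernel is smooth and locally finite. A tuple of level $n'$ has a carrier of diameter at most $3\delta$. A contributing cluster thus has a carrier of diameter at most $3k\delta$, which contains the output variables and lies within $\delta$ of each $x_a$. Hence the range is at most $(3k+2)\delta\leqslant\eps_n$. Finally, $\beta$ is a cochain map because $\iota K_\delta$ is.

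\medskip

\noindent\textit{The composite $\beta\alpha_{n'}$.} Since $\pi\iota=1$, it sends $\theta$ to $\theta\circ\Sym^k(K_\delta)$. By \eqref{eq:parametrix}, the symmetrization of
\[
\sum_{a=1}^kK_\delta^{\otimes(a-1)}\otimes P_\delta\otimes1^{\otimes(k-a)}
\]
is a homotopy between $\Sym^k(K_\delta)$ and the identity. Precomposition with it preserves smoothness of kernels and increases the range by at most $2\delta$. As $\eps_{n'}+2\delta\leqslant\eps_n$, it gives the required homotopy.

\medskip

\noindent\textit{The composite $\alpha_n\beta$.} It sends $\theta$ to $\theta\circ\Sym^k(\iota K_\delta\pi)$. The map $\iota K_\delta\pi\colon\tV_n(M)\to\tV_{n'}(M)$ is homotopic to $\iota\pi$ through $\iota P_\delta\pi$, and $\iota\pi$ is homotopic to the inclusion through $\eta$. Applied to $V_\sigma$, each of these maps introduces only balls of level $n'$ whose cores come within $\delta$ of $\bigcap_aC_{i_a}$. These balls lie in $B_\sigma$, because $3\delta<2^{-n-1}$. So none of the maps enlarges carriers.

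The induced homotopy on $\Sym^k$ then does not enlarge the carrier of any factor. In particular, it sends a summand with disconnected carrier to such summands. Precomposition with it therefore maps $\gr^k\DD_{n'}$ to $\gr^k\DD_n$, and is a homotopy between $\alpha_n\beta$ and the restriction map.
\end{proof}

\subsection{Restriction to disks}
The carrier of a cluster need not be a disk. The following descent statement lets us return to the operad $\cP_M$. Let $j_!$ be the left adjoint of $j^*$.

\begin{proposition}\label{prop:disks}
If $\cQ\to j^*\F$ is a resolution by a cell $\cP_M$-algebra, then $j_!\cQ\to\F$ is a cofibrant resolution.
\end{proposition}

\begin{proof}
The algebra $j_!\cQ$ is the cell $\cP$-algebra on the same generators. Fix $U$, and consider the poset of finite, possibly empty, disjoint unions of disks $W=\bigsqcup_aD_a\subset U$. Put $\cQ(W)=\bigotimes_a\cQ(D_a)$. As a graded functor of $W$, this is a sum of representable functors tensored with projective objects. There is one summand for each finite family of generators with disjoint colors, represented by the union of these colors. The differential is triangular, so the diagram is cofibrant. Its colimit $j_!\cQ(U)$ is therefore a homotopy colimit.

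The complexes $\cQ(D_a)$ and $\F(D_a)$ are cofibrant, so $\cQ(W)\to\bigotimes_a\F(D_a)=\F(W)$ is a quasi-isomorphism. It remains to show that $\hocolim_W\F(W)\to\F(U)$ is one. Filter by polynomial degree and by the degree in $V$, and evaluate on a test space $T$. Since coinvariants of finite groups are exact, we are reduced to the map
\[
\hocolim_W\Gamma_c(W^l,\mathcal S)\longrightarrow\Gamma_c(U^l,\mathcal S)\ ,
\]
where $\mathcal S$ is the sheaf of continuous maps from $T$ to local sections of $V^{\boxtimes l}$. The bar complex computing the source is $\Gamma_c$ of a complex of sheaves of $C^\infty$-modules on $U^l$. Its stalk at $x$ is $\mathcal S_x$ tensored with the chains on the poset of those $W$ with $x\in W^l$. This poset is nonempty and downward directed, hence contractible. So the complex resolves $\mathcal S$. We conclude because $\Gamma_c$ is exact on sheaves of $C^\infty$-modules.
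\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every element of $\tF(U)(T)$ lies in $\tF_n(U)(T)$ for large $n$. Evaluating a path of derivations on it gives a germ, so there is a cochain map
\[
\Path(\DD_\bullet)\longrightarrow\Der(\tF,\F^+)\ .
\]
Its composite with \eqref{eq:limit} is induced by the quasi-isomorphism $\F\to\F^+$, so it is itself a quasi-isomorphism. Together with Propositions~\ref{prop:poincare} and~\ref{prop:kernel}, this gives quasi-isomorphisms
\[
\Path(\cO_{\eps_\bullet})[-1]\longrightarrow\Path(\cK_{\eps_\bullet})\longrightarrow\Path(\DD_\bullet)\longrightarrow\Der(\tF,\F^+)\ .
\]
Their composite sends $I$ to $\{I,\pi(-)\}$. It thus equals the composite
\[
\Path(\cO_{\eps_\bullet})[-1]\longrightarrow\LL\longrightarrow\Der(\tF,\hF)\longrightarrow\Der(\tF,\F^+)\ .
\]
Here the first map is the quasi-isomorphism \eqref{eq:fixed}, and the last is induced by the quasi-isomorphism $\hF\to\F^+$. Hence the middle map is a quasi-isomorphism. Lemma~\ref{lem:action} gives $\LL\simeq\Def(\hF)\simeq\Def(\F)$.

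For $\cQ$ as in Proposition~\ref{prop:disks}, the same lemma shows that
\[
\LL\longrightarrow\Der(j_!\cQ,\hF)=\Der(\cQ,j^*\hF)
\]
is a quasi-isomorphism. Applying the lemma to $j^*\hF$ gives $\LL\simeq\Def(j^*\F)$.
\end{proof}

\begin{corollary}\label{cor:main}
The following hold over both $\cP$ and $\cP_M$, for $R$ Artinian or $R=\R[[t]]$.
\begin{enumerate}
\item Every deformation of $\F$ over $R$ is quasi-isomorphic to $\F_I$ for an effective theory $I$.
\item Two effective theories give equivalent deformations if and only if they are gauge equivalent.
\item The complex of derived $R$-linear derivations of the deformation given by $I$ is quasi-isomorphic to $\LL\otimes R$ with differential twisted by $I$. An element $J$ acts by $\{J,-\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
A quasi-isomorphism of dg Lie algebras induces a bijection on gauge classes of Maurer--Cartan elements with coefficients in $\mathfrak m$, also in the complete case \cite{DR15}. Apply this to the two projections of $\LL'$ in the proof of Lemma~\ref{lem:action}. This gives (1) and (2). After twisting by a Maurer--Cartan element, both projections remain quasi-isomorphisms by the $\mathfrak m$-adic filtration, which gives (3).
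\end{proof}

\section{Local Lagrangians}

\noindent We now relate the cohomology of $\LL$ to Lagrangian densities. We then treat two examples: the scalar field, and the free topological theories of \cite[Section~5]{ET26}.

\subsection{Polynomial interactions}
Let $\LL^{\mathrm{pol}}\subset\LL$ be the dg Lie subalgebra of paths whose polynomial degree is bounded independently of $s$ and of the position in $M$. We write $H^\bullet_M(M^N,V^{\boxtimes N})$ for the hypercohomology of the complex of sheaves $(V^{\boxtimes N},Q)$ with supports in the diagonal $M\subset M^N$.

\begin{proposition}\label{prop:local}
There are isomorphisms
\[
H^i(\LL^{\mathrm{pol}})\cong\bigoplus_{N\geqslant1}H^{i-1}_M\bigl(M^N,V^{\boxtimes N}\bigr)^{\mathbb S_N}\ ,
\]
and the map $H^i(\LL^{\mathrm{pol}})\to H^i(\Def(\F))$ is injective.
\end{proposition}

\begin{proof}
The argument for \eqref{eq:fixed} also applies with a bound on the polynomial degree, so we may work in $\Path(\cO_{\eps_\bullet})$. By \eqref{eq:wick}, the Wick ordering operator $e^{\partial_G}$ replaces $Q+\Delta$ by $Q$. The projection to each polynomial degree $N$ is then a cochain map, and the polynomial part is the direct sum of these components. This proves injectivity.

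Fix $N$, and let $\Gamma_n$ be the complex of smooth sections of $V^{\boxtimes N}$ over $M^N\setminus Z_{\eps_n}$. The sections of range at most $\eps_n$ form the kernel of the restriction $\Gamma(M^N)\to\Gamma_n$. By a cutoff argument, the image of $\Gamma_{n+1}$ in $\Gamma_n$ equals the image of $\Gamma(M^N)$. So the tower of cokernels has zero transition maps, and $\Gamma_\bullet$ satisfies the Mittag-Leffler condition. The homotopy limit of the kernels is therefore the homotopy fiber of
\[
\Gamma(M^N)\longrightarrow\lim_n\Gamma_n=\Gamma(M^N\setminus M)\ .
\]
As the sheaves are fine, this fiber computes the cohomology with supports in the diagonal.
\end{proof}

\subsection{The scalar field}
Let $M$ be $\R^m$ or a flat torus, and consider the massive scalar field. Write $Q_a$ for the operator $\mu^2-\nabla^2$ in the $a$-th variable of $M^N$, and let $\mathcal B_N$ be the space of hyperfunctions on $M^N$ supported on the diagonal. A Lagrangian of degree $N$ with finitely many derivatives defines a distribution in $\mathcal B_N$. General elements of $\mathcal B_N$ may involve infinitely many derivatives, like the strictly localizable fields of Jaffe \cite{Jaf67}.

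\begin{proposition}\label{prop:scalar}
We have
\[
H^1(\LL^{\mathrm{pol}})\cong\bigoplus_{N\geqslant1}\Bigl(\mathcal B_N\Big/\sum_aQ_a\mathcal B_N\Bigr)^{\mathbb S_N}\ ,
\]
and every such class extends to a deformation of $\F$ over $\R[[t]]$. If $M$ is a flat torus and $m\geqslant2$, some class with $N=4$ contains no distribution.
\end{proposition}

\begin{proof}
The complex $V^{\boxtimes N}$ is the Koszul complex of $Q_1,\ldots,Q_N$, in degrees $-N$ to $0$. The symbols of these operators form a regular sequence. For systems with constant coefficients, this implies that the Koszul complex of sheaves is a resolution of the solution sheaf, both for smooth functions and for hyperfunctions. The two solution sheaves agree because the system is elliptic. For these facts, see \cite{Kom68}.

Hyperfunctions form a flabby sheaf, so the cohomology with supports is that of the Koszul complex of $\mathcal B_N$. Proposition~\ref{prop:local} now gives the formula for $H^1$, and shows that $H^2(\LL^{\mathrm{pol}})=0$. Every class in $H^1$ therefore extends, order by order, to a Maurer--Cartan element.

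\medskip

\noindent Let $M$ be a torus. Take $\xi_1,\ldots,\xi_4\in\mathbb C^m$ with $\xi_a\cdot\xi_a=\mu^2$ and $\sum_a\xi_a=0$. The function $\exp(\sum_a\xi_a\cdot x_a)$ is well defined and analytic near the diagonal of $M^4$, and is killed by every $Q_a$. Pairing with it gives an \emph{amplitude}, a function of $\xi$ that depends only on the class of an element of $\mathcal B_4$. A distribution has finite order, so its amplitude is a polynomial in $\xi$. Now put
\[
f(z)=\sum_{n\geqslant0}\frac{z^{2n}}{(8n)!}\ ,\qquad A(\xi)=\sum_{a<b}f(\xi_a\cdot\xi_b)\ .
\]
The entire function $A$ has order $1/2$, so $A(\partial)$ is a local operator on hyperfunctions. Applied to the delta function of the diagonal, it gives a symmetric element of $\mathcal B_4$ with amplitude $\operatorname{vol}(M)A(\xi)$. Since $m\geqslant2$, for each real $z$ there are $p,q\in\mathbb C^m$ of size $O(1+|z|)$ with $p\cdot p=q\cdot q=\mu^2$ and $p\cdot q=z$. At $\xi=(p,-p,q,-q)$ we have $A(\xi)=2f(\mu^2)+4f(z)$, which grows faster than any polynomial in $z$.
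\end{proof}

\subsection{Free topological theories}
Let $W$ be a finite-dimensional graded vector space with a nondegenerate graded symmetric pairing $W\otimes W\to\R[m+1]$. Take $V(U)=W\otimes\Omega^\bullet_c(U)$ on $\R^m$, with the de Rham differential. Then $\F$ is the completed version, at $\hbar=1$, of the algebra whose non-formality for $m\geqslant2$ and $W\neq0$ is proved in \cite[Section~5]{ET26}. In this case the main theorem gives the answer predicted by \cite{Fra13,CW15}.

\begin{proposition}
The group $H^i(\Def(\F))$ is the part of $\Sym^{\geqslant1}(W[-m])$ of degree $i+m-1$.
\end{proposition}

\begin{proof}
Apply Wick ordering, so that the differential of $\cO_\eps$ becomes $Q$. The barycenter map presents $Z_\eps\subset(\R^m)^N$ as a trivial bundle of convex bodies of dimension $m(N-1)$. The tower $\cO_{\eps_\bullet}$ is interleaved with the tower of forms with vertically compact support in the interiors of these bodies. By the Poincar\'e lemma with compact supports, fiber integration is a quasi-isomorphism from each term of the latter tower to the de Rham complex of $\R^m$ with coefficients in the constant sheaf $\Sym^{\geqslant1}(W[-m])[m]$. These maps commute with the transition maps, so the result follows from Theorem~\ref{thm:main}.
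\end{proof}

\noindent For abelian Chern--Simons theory on $\R^3$ we have $W=\mathfrak a[2]$, where $\mathfrak a$ carries a nondegenerate symmetric form. The groups $H^0$, $H^1$ and $H^2$ are then $\Lambda^2\mathfrak a$, $\Lambda^3\mathfrak a$ and $\Lambda^4\mathfrak a$. Thus the infinitesimal automorphisms are the rotations of $\mathfrak a$, and the first-order deformations are exactly the cubic Chern--Simons vertices.

\begin{thebibliography}{BDK21}

\bibitem[BD04]{BD04} A.~Beilinson and V.~Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem[BDK21]{BDK21} B.~Bakalov, A.~De Sole and V.~G.~Kac, \emph{Computation of cohomology of vertex algebras}, Jpn. J. Math. 16 (2021).

\bibitem[BSV24]{BSV24} S.~Bruinsma, A.~Schenkel and B.~Vicedo, \emph{Universal first-order Massey product of a prefactorization algebra}, Comm. Math. Phys. 405 (2024).

\bibitem[CFG26]{CFG26} K.~Costello, J.~Francis and O.~Gwilliam, \emph{Chern--Simons factorization algebras and knot polynomials}, arXiv:2602.12412.

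\bibitem[CG17]{CG17} K.~Costello and O.~Gwilliam, \emph{Factorization algebras in quantum field theory, Vol.~1}, Cambridge University Press, 2017.

\bibitem[CG21]{CG21} K.~Costello and O.~Gwilliam, \emph{Factorization algebras in quantum field theory, Vol.~2}, Cambridge University Press, 2021.

\bibitem[Cos11]{Cos11} K.~Costello, \emph{Renormalization and effective field theory}, Mathematical Surveys and Monographs 170, AMS, 2011.

\bibitem[CW15]{CW15} D.~Calaque and T.~Willwacher, \emph{Triviality of the higher formality theorem}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[DR15]{DR15} V.~Dolgushev and C.~Rogers, \emph{A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015).

\bibitem[ET26]{ET26} C.~Emprin and A.~Takeda, \emph{Non-formality of prefactorization algebras}, arXiv:2611.33125.

\bibitem[FG12]{FG12} J.~Francis and D.~Gaitsgory, \emph{Chiral Koszul duality}, Selecta Math. 18 (2012).

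\bibitem[Fra13]{Fra13} J.~Francis, \emph{The tangent complex and Hochschild cohomology of $E_n$-rings}, Compos. Math. 149 (2013).

\bibitem[Haw18]{Haw18} E.~Hawkins, \emph{A cohomological perspective on algebraic quantum field theory}, Comm. Math. Phys. 360 (2018).

\bibitem[Hin97]{Hin97} V.~Hinich, \emph{Homological algebra of homotopy algebras}, Comm. Algebra 25 (1997).

\bibitem[Hin15]{Hin15} V.~Hinich, \emph{Rectification of algebras and modules}, Doc. Math. 20 (2015).

\bibitem[Hol09]{Hol09} S.~Hollands, \emph{Axiomatic quantum field theory in terms of operator product expansions: general framework, and perturbation theory via Hochschild cohomology}, SIGMA 5 (2009), 090.

\bibitem[Jaf67]{Jaf67} A.~Jaffe, \emph{High-energy behavior in quantum field theory I. Strictly localizable fields}, Phys. Rev. 158 (1967).

\bibitem[Kom68]{Kom68} H.~Komatsu, \emph{Resolutions by hyperfunctions of sheaves of solutions of differential equations with constant coefficients}, Math. Ann. 176 (1968).

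\bibitem[Weg74]{Weg74} F.~Wegner, \emph{Some invariance properties of the renormalization group}, J. Phys. C 7 (1974).

\end{thebibliography}

\end{document}
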